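\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\pa}{\partial}

\begin{document}

\title{On algebraic crossing formulas for multiple SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
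We determine which connection probabilities of multiple SLE$_\kappa$, $8/3<\kappa<8$, are algebraic functions of the marked points. With six or more marked points, algebraic partition functions exist for exactly seven values of $\kappa$, and we compute all of them. They are given by the theta functions of the root lattices $0,A_1,A_2,D_4,E_6,E_7,E_8$ at the period matrix of a hyperelliptic curve. The lattice $A_2$ yields the three-state Potts counterpart of Izyurov's formula for the FK--Ising model. As a corollary, we answer a question of Izyurov: his parity events and their complements are the only FK--Ising connection events with algebraic probability.
\end{abstract}

\maketitle

\section{Introduction}

The scaling limit of a single interface in a critical planar lattice model is expected, and in several cases known, to be an SLE$_\kappa$ curve \cite{Schramm}. If the boundary conditions change at $2N$ points, there are $N$ interfaces, and conformal invariance no longer fixes their law. As explained in \cite{BBK,Dubedat}, the missing datum is a \emph{partition function}. This is a function $Z$ on $\X_N=\{x_1<\dots<x_{2N}\}$ that is M\"obius covariant with weight $h=\frac{6-\kappa}{2\kappa}$ at each point and solves the Belavin--Polyakov--Zamolodchikov (BPZ) equations
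\begin{equation}\label{eq:BPZ}
\cD_iZ:=\frac{\kappa}{2}\pa_i^2Z+\sum_{j\neq i}\left(\frac{2\,\pa_jZ}{x_j-x_i}-\frac{2hZ}{(x_j-x_i)^2}\right)=0,\qquad i=1,\dots,2N.
\end{equation}

The solutions are by now well understood. Let $\LP_N$ be the set of \emph{link patterns}, that is, planar pairings of $\{1,\dots,2N\}$. For every $\kappa\in(0,8)$, there are positive, M\"obius covariant solutions $Z_\alpha$, $\alpha\in\LP_N$, continuous in $\kappa$, such that $Z_\emptyset=1$ and
\begin{equation}\label{eq:ASY}
\lim_{x_j,x_{j+1}\to\xi}(x_{j+1}-x_j)^{2h}Z_\alpha=
\begin{cases}
Z_{\alpha/j}(x_1,\dots,x_{j-1},x_{j+2},\dots,x_{2N}),&\{j,j+1\}\in\alpha,\\
0,&\text{otherwise},
\end{cases}
\end{equation}
where $\alpha/j$ is $\alpha$ with the link $\{j,j+1\}$ removed. See \cite{FLPW} for this statement, and \cite{KP,PW} for earlier constructions. We denote the complex span of the $Z_\alpha$ by $\cS_N$. By \cite{FK}, it contains all covariant solutions of power-law growth; see also \cite{CHW}.

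Throughout the paper, $\kappa\in(8/3,8)$, and we put
\[
d:=-2\cos(4\pi/\kappa)\in(0,2],\qquad q:=d^2.
\]
Let $\ell(\alpha,\beta)$ be the number of loops formed by drawing $\alpha$ above the real line and $\beta$ below it. The \emph{connection probabilities} with exterior wiring $\beta\in\LP_N$ are
\begin{equation}\label{eq:P}
\PP_\beta(\alpha):=\frac{d^{\,\ell(\alpha,\beta)}Z_\alpha}{Z^\beta},\qquad Z^\beta:=\sum_{\alpha\in\LP_N}d^{\,\ell(\alpha,\beta)}Z_\alpha .
\end{equation}
They were predicted in \cite{FSKZ} to describe how the interfaces pair up the marked points in the critical random-cluster model with cluster weight $q$ (for $\kappa>4$) and in the loop $O(d)$ model. For the FK--Ising model, $\kappa=16/3$, this was proved by Feng, Peltola and Wu \cite{FPW}. For $N=2$ and all $\kappa$, Miller and Werner \cite{MW} proved the corresponding statement for conformal loop ensembles.

We will need some notation for the boundary arcs. Put $I_l:=(x_{2l-1},x_{2l})$ and $J_l:=(x_{2l},x_{2l+1})$, where $J_N$ runs from $x_{2N}$ to $x_1$ through $\infty$. The chords of $\alpha$ cut the upper half-plane $\HH$ into $N+1$ regions, each touching only $I$-arcs or only $J$-arcs. This defines two non-crossing partitions $\pi_I(\alpha),\pi_J(\alpha)$ of $\{1,\dots,N\}$. Their numbers of blocks satisfy $k_I(\alpha)+k_J(\alpha)=N+1$, and $\alpha\mapsto\pi_I(\alpha)$ is a bijection onto all non-crossing partitions. For $\beta_0:=\{\{1,2\},\{3,4\},\dots\}$, we have $\ell(\alpha,\beta_0)=k_I(\alpha)$. This wiring corresponds to the arcs $I_l$ being wired, but not to each other. Dually, it corresponds to the setup of \cite{Izyurov}, where the $I_l$ are free and $\pi_I$ records the dual clusters.

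The general formulas for $Z_\alpha$ are multiple Coulomb gas integrals \cite{FLPW} or, for small $N$, hypergeometric series \cite{Zhan}. In a few cases, much simpler answers are known for all $N$:
\begin{itemize}
\item For $\kappa=6$ and $\kappa=3$, the function $Z^\beta=\sum_\alpha Z_\alpha$ equals $1$ and $\mathrm{Pf}[(x_j-x_i)^{-1}]$ respectively, see \cite{KP}.
\item For $\kappa=4$, every $Z_\alpha$ is a linear combination of products of the factors $(x_j-x_i)^{\pm1/2}$, see \cite{KW,PW}.
\item For $\kappa=16/3$, Izyurov \cite{Izyurov} found that, up to a constant, the partition function for the wiring $\beta_0$ is
\[
\prod_{l=1}^N(x_{2l}-x_{2l-1})^{-\frac18}\Big(\sum_{\sigma\in\{\pm1\}^N}\prod_{k<l}\chi_{kl}^{\sigma_k\sigma_l/4}\Big)^{\frac12},
\]
where $\chi_{kl}$ is a cross-ratio of the endpoints of $I_k$ and $I_l$. Extending a result of \cite{ChS}, he also obtained quadratic irrational expressions \cite{IzyurovFree,Izyurov} for the probabilities of the \emph{parity events}
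\[
\cE_S:=\{\text{every block of }\pi_I\text{ contains an even number of elements of }S\},
\]
where $S\subset\{1,\dots,N\}$ has even size.
\end{itemize}
All these functions are \emph{algebraic} over $\C(x_1,\dots,x_{2N})$. Izyurov asked in \cite{Izyurov} whether the remaining FK--Ising connection probabilities, or at least some of them, are quadratic irrational too. More broadly, one would like to know which models have formulas of this kind, and what the formulas are. We answer both questions.

Let $\Lambda\subset\R^r$ be one of the following root lattices, with roots of squared length $2$, and let $\Lambda^*$ be its dual:
\begin{equation}\label{eq:table}
\begin{array}{c|ccccccc}
\Lambda&0&A_1&A_2&D_4&E_6&E_7&E_8\\ \hline
r&0&1&2&4&6&7&8\\
\kappa=48/(8+r)&6&16/3&24/5&4&24/7&16/5&3\\
q=|\Lambda^*/\Lambda|&1&2&3&4&3&2&1
\end{array}
\end{equation}
Put $G:=\Lambda^*/\Lambda$ and $G_0:=\{\nu\in G^N:\sum_l\nu_l=0\}$. We call $\nu\in G_0$ \emph{neutral} for a partition if it sums to zero over each block. For $n\in(\R^r)^N$ with zero sum, consider the bounded harmonic function $\HH\to\R^r$ that is constant on each $J_l$, has zero normal derivative on each $I_l$, and increases by $n_l$ along $I_l$. Let $Q_I(n)$ be its Dirichlet integral. With $R(t):=\prod_i(t-x_i)$, define
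\[
\Theta_\nu:=\sum_{\substack{n_l\in\nu_l\\ n_1+\dots+n_N=0}}e^{-\pi Q_I(n)},\qquad
D_I:=\det\left[\frac1\pi\int_{I_l}\frac{t^{k-1}\,dt}{\sqrt{|R(t)|}}\right]_{k,l=1}^{N-1}.
\]

\begin{thm}\label{thm:theta}
For each column of \eqref{eq:table}, each $N\geq1$ and each $\nu\in G_0$,
\begin{equation}\label{eq:theta}
\sum_{\alpha:\ \nu\text{ is neutral for }\pi_I(\alpha)}d^{\,k_I(\alpha)-N}Z_\alpha=\prod_{i<j}(x_j-x_i)^{-\frac r8}\;D_I^{-\frac r2}\;\Theta_\nu .
\end{equation}
In particular, $\PP_{\beta_0}(\nu\text{ is neutral for }\pi_I)=\Theta_\nu/\Theta_0$.
\end{thm}

Our main result says that these functions are algebraic and that, apart from four exceptions with four marked points, nothing else is.

\begin{thm}\label{thm:main}
Let $\kappa\in(8/3,8)$ and $N\geq2$.
\begin{enumerate}
\item If $\kappa$ appears in \eqref{eq:table}, the algebraic elements of $\cS_N$ are exactly the linear combinations of the functions \eqref{eq:theta}. This space is also the span of the $Z^\beta$, $\beta\in\LP_N$.
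\item If $N=2$ and $\kappa\in\{\frac{40}{7},\frac{40}{9},\frac{40}{11},\frac{40}{13}\}$, all elements of $\cS_N$ are algebraic.
\item In all other cases, no non-zero element of $\cS_N$ is algebraic.
\end{enumerate}
Moreover, for any $\beta\in\LP_N$ and any non-constant $\varphi:\LP_N\to\C$, the expectation $\E_\beta[\varphi]$ is algebraic if and only if $\sum_\alpha\varphi(\alpha)d^{\,\ell(\alpha,\beta)}Z_\alpha$ is.
\end{thm}

Thus, for $N\geq3$ and $q\notin\{2,3,4\}$, every non-trivial connection event has a transcendental probability. This includes percolation, where the algebraic elements of $\cS_N$ are the constants. For the three-state Potts value of $\kappa$, we get the following.

\begin{cor}\label{cor:potts}
Let $\kappa=24/5$. For every $N$, the partition function $Z^{\beta_0}$ is the algebraic function
\[
3^{N/2}\prod_{i<j}(x_j-x_i)^{-1/4}\,D_I^{-1}\,\Theta_0,
\]
where $\Theta_0$ is built from the lattice $A_2$. The probabilities \eqref{eq:P} are all algebraic if and only if $N\leq4$.
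\end{cor}

\begin{proof}
The formula is the case $\nu=0$ of \eqref{eq:theta}. By \cite{DGG},
\begin{equation}\label{eq:meander}
[d^{\,\ell(\alpha,\beta)}]_{\alpha,\beta\in\LP_N}\text{ is invertible unless }d=2\cos(\pi k/m)\text{ with }1\leq k<m\leq N+1.
\end{equation}
So, for $d=\sqrt3$ and $N\leq4$, the $Z^\beta$ span $\cS_N$. On the other hand, $\Theta_\nu=\Theta_{-\nu}$, so the algebraic elements form a space of dimension at most $(3^{N-1}+1)/2$. For $N\geq5$, this is less than the Catalan number $\dim\cS_N$.
\end{proof}

For example, let $N=2$, let $L$ be the extremal distance between $I_1$ and $I_2$, and put $p=e^{-2\pi L}$. Then $Q_I(n)=L|n_1|^2$, and the $q=3$ crossing probability is a ratio of cubic theta functions:
\[
\PP_{\beta_0}(I_1\leftrightarrow I_2)=\frac{\sum_{u,v\in\Z+1/3}p^{\,u^2+uv+v^2}}{\sum_{u,v\in\Z}p^{\,u^2+uv+v^2}}.
\]
In general, colour the blocks of $\pi_I$ independently and uniformly by elements of $G$. Then $\Theta_\nu/\Theta_0$ is the characteristic function of the colours of $I_1,\dots,I_N$. So Theorem \ref{thm:theta} gives the joint law of the boundary Potts spins for $q=2,3,4$.

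For the FK--Ising model, we obtain a complete answer to Izyurov's question.

\begin{cor}\label{cor:ising}
Let $\kappa=16/3$ and $\cE\subset\LP_N$. Then $\PP_{\beta_0}(\cE)$ is algebraic if and only if $\cE$ or its complement is a parity event $\cE_S$. If $N\geq3$, none of the individual probabilities $\PP_\beta(\alpha)$ is algebraic.
\end{cor}

By \cite{FPW}, Corollary \ref{cor:ising} is a statement about scaling limits of lattice probabilities. For other $q\in[1,4)$, the identification of \eqref{eq:P} with the lattice limit is conjectured in \cite{FPW}, where it is pointed out that it should follow from the convergence of interfaces. Convergence of a single interface for $1\leq q\leq4$ was recently announced in \cite{OpenAI}; see also \cite{ADHLM} for $q=4$. We do not prove this identification here. Our theorems concern the functions \eqref{eq:P} and do not depend on it.

Several ingredients have a long history. Deciding algebraicity through monodromy goes back to Schwarz \cite{Schwarz}, and the case $N=2$ of items (1)--(3) is essentially his list. For the Knizhnik--Zamolodchikov equation, the same problem was studied in \cite{ST}. It is well known that conformal blocks and Coulomb gas integrals carry Temperley--Lieb representations of the braid group \cite{TK,FFK,Lawrence}. The finite Jones representations were found in \cite{Jones,GJ}, see also \cite{FLW}; we reprove the little we need of this. Here we have to know the monodromy in the probabilistic basis $Z_\alpha$, including the rational $\kappa$ at which the representation is not semisimple, because it is the failure of semisimplicity that makes the remaining FK--Ising probabilities transcendental.

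Formula \eqref{eq:theta} was suggested by the following heuristic, which plays no role in the proofs. For the Lie algebra $\mathfrak g$ with root lattice $\Lambda$, the coset $(\mathfrak g_1\oplus\mathfrak g_1)/\mathfrak g_2$ of \cite{GKO} has the central charge of SLE$_\kappa$. The twist field exchanging the two factors has weight $r/16=h$, and correlations of twist fields are hyperelliptic theta functions \cite{Zam}. The list \eqref{eq:table} is the simply laced part of the exceptional series \cite{MMS,Deligne}. For four points, the relation between conformal blocks and torus characters is studied in \cite{CGL}. We are not aware of an earlier statement of \eqref{eq:theta} for general $N$ with $\Lambda=A_2$, $E_6$ or $E_7$.

The rest of the paper has four sections. In Section \ref{sec:BPZ}, we continue the solutions of \eqref{eq:BPZ} to complex configurations and describe them near a collision of two points. In Section \ref{sec:monodromy}, we compute the monodromy and find when it can be finite. In Section \ref{sec:theta}, we prove Theorem \ref{thm:theta}: the two sides of \eqref{eq:theta} have the same unitary monodromy, so the maximum principle applies to their difference. In Section \ref{sec:proof}, we prove Theorem \ref{thm:main} and Corollary \ref{cor:ising}.

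\section{The BPZ equations}\label{sec:BPZ}

We put $\gamma:=8/\kappa-1\in(0,2)$ and $a:=e^{2\pi\ii/\kappa}$, so that
\[
-2h+\gamma=2/\kappa,\qquad e^{-2\pi\ii h}=-a^{-3},\qquad d=-a^2-a^{-2}.
\]
By a \emph{solution}, we mean a smooth function $Z:\X_N\to\C$ that satisfies \eqref{eq:BPZ}, is translation invariant, and is homogeneous of degree $-2Nh$. No growth condition is imposed. Let $\Conf\subset\C^{2N}$ be the set of tuples of distinct points.

\begin{lem}\label{lem:cont}
Every solution extends analytically along every path in $\Conf$. At each point of $\Conf$, the holomorphic germs satisfying \eqref{eq:BPZ} form a finite-dimensional space.
\end{lem}

\begin{proof}
Equation \eqref{eq:BPZ} expresses $\pa_i^2Z$ through derivatives of order at most one. By induction on the order, every derivative of $Z$ is a combination of the derivatives $\prod_{i\in S}\pa_iZ$, $S\subset\{1,\dots,2N\}$, with coefficients holomorphic in $\Conf$. Hence, the vector $U$ of these derivatives satisfies a linear system
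\begin{equation}\label{eq:pfaff}
\pa_iU=M_i(x)U,\qquad i=1,\dots,2N,
\end{equation}
with $M_i$ holomorphic in $\Conf$. Suppose $U$ is given near the centre of a ball in $\Conf$. Integrating \eqref{eq:pfaff} along the radii produces a holomorphic function on the ball. It agrees with $U$ near the centre, and so satisfies \eqref{eq:pfaff} on the whole ball. It is determined by its value at the centre.
\end{proof}

By a \emph{wall point}, we mean a point of $\C^{2N}$ at which exactly two coordinates coincide. The equations are symmetric under permutations, so we may label these coordinates $x_j,x_{j+1}$. We then write
\[
s:=x_{j+1}-x_j,\qquad \xi:=\tfrac12(x_j+x_{j+1}).
\]
A function is called \emph{regular} if it is holomorphic near the wall point and even in $s$.

\begin{lem}\label{lem:frob}
Near a wall point, every branch of a solution has a unique representation
\begin{equation}\label{eq:frob}
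Z=s^{-2h}A+s^{2/\kappa}B
\end{equation}
with $A,B$ regular. The restriction $A|_{s=0}$ does not depend on $\xi$, and it vanishes identically only if $A$ does.
\end{lem}

\begin{proof}
By translation invariance, $Z$ is a function of $s$ and of $y_k:=x_k-\xi$, $k\neq j,j+1$. We have $\pa_j=\frac12\pa_\xi-\pa_s$ and $\pa_{j+1}=\frac12\pa_\xi+\pa_s$, where $\pa_\xi=-\sum_k\pa_{y_k}$. Put $\vartheta:=s\pa_s$. For $k\neq j,j+1$, the coefficient of $\pa_s$ in $\cD_k$ is $-2s/((x_j-x_k)(x_{j+1}-x_k))$. Therefore, the equations $\cD_kZ=0$ and $\frac{s^2}{2}(\cD_j+\cD_{j+1})Z=0$ take the form
\begin{equation}\label{eq:fuchs}
\pa_{y_k}^2Z=K_kZ,\qquad p(\vartheta)Z=s^2KZ,\qquad p(\mu):=\tfrac\kappa2(\mu+2h)(\mu-\tfrac2\kappa).
\end{equation}
Here $K_k$ has order one in $\vartheta,\pa_y$, while $K$ has order two and involves only $\pa_y$. All coefficients are regular.

The first equation in \eqref{eq:fuchs} lowers the total order of a monomial in $\vartheta,\pa_y$. The second lowers its degree in $\vartheta$ without raising the total order. Hence, the vector $U$ of the derivatives $\vartheta^e\prod_{k\in S}\pa_{y_k}Z$, $e\in\{0,1\}$, satisfies $\vartheta U=MU$ with $M$ holomorphic at $s=0$. By Gronwall's inequality, $Z$ grows at most like a power of $|s|^{-1}$ as $s\to0$ in a sector, locally uniformly in $y$.

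The half-turn $s\mapsto e^{\ii\pi}s$ acts on the finite-dimensional space of local solutions. Decompose $Z$ into generalized eigenvectors of this action. Each of them is a polynomial in $\log s$ whose coefficients are a fixed power of $s$ times single-valued even functions. By the growth bound, these functions are meromorphic at $s=0$. So each non-zero component is a convergent series
\[
\sum_{m\geq0}s^{\mu+2m}c_m(y,\log s),\qquad c_0\not\equiv0,
\]
with $c_m$ polynomial in $\log s$. By \eqref{eq:fuchs}, $p(\mu+\pa_{\log s})c_0=0$. Thus $\mu\in\{-2h,2/\kappa\}$ and, the roots being simple, $c_0$ contains no logarithm. The roots differ by $\gamma\in(0,2)$, so $p(\mu+2m)\neq0$ for $m\geq1$. Hence \eqref{eq:fuchs} determines $c_m$ from $c_0,\dots,c_{m-1}$, and no logarithms appear.

This proves \eqref{eq:frob} and shows that $A|_{s=0}\equiv0$ implies $A\equiv0$. The representation is unique since $\gamma\notin2\Z$. Finally, $\cD_j-\cD_{j+1}$ is the sum of $-\kappa\pa_\xi\pa_s+2s^{-1}\pa_\xi$ and an operator that is holomorphic at $s=0$ and does not involve $\pa_s$. The coefficient of $s^{-2h-1}$ in $(\cD_j-\cD_{j+1})Z=0$ gives $(8-\kappa)\pa_\xi A|_{s=0}=0$.
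\end{proof}

By uniqueness in \eqref{eq:frob}, if $Z$ is continued along a path that runs close to the wall with $s>0$, then $A|_{s=0}$ is continued along the corresponding path in the wall.

For a solution $Z$ and $x\in\X_N$, let $(\sigma_jZ)(x)$ be the value obtained by continuing $Z$ while $x_j$ and $x_{j+1}$ make a counterclockwise half-turn about their midpoint. By the symmetry of the equations, $\sigma_jZ$ is again a solution, and $\sigma_1,\dots,\sigma_{2N-1}$ define an action of the braid group $B_{2N}$. The branches of $Z$ form its orbit under the pure braid group, which has finite index in $B_{2N}$.

Define $E_j$ by $\sigma_j=a+a^{-1}E_j$. Applying \eqref{eq:frob} at real wall points, we see that $\sigma_j$ multiplies the two terms by $-a^{-3}$ and $a$ respectively. Hence,
\begin{equation}\label{eq:E}
E_jZ=d\,s^{-2h}A,\qquad E_j^2=dE_j,\qquad\sigma_j^{-1}=a^{-1}+aE_j .
\end{equation}
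We also put $L_jZ:=A|_{s=0}=\lim_{s\downarrow0}s^{2h}Z$, a function of the remaining $2N-2$ points.

\begin{lem}\label{lem:liouville}
A solution with $L_jZ=0$ for all $j=1,\dots,2N-1$ is zero.
\end{lem}

\begin{proof}
By Lemma \ref{lem:frob} and \eqref{eq:E}, $\sigma_jZ=aZ$ for all $j$. The function $\Psi:=\prod_{i<k}(x_k-x_i)^{2/\kappa}$ transforms in the same way, so $f:=Z/\Psi$ is single-valued and symmetric on $\Conf$. Near any wall point, $f=s^{-\gamma}\tilde A+\tilde B$ with $\tilde A,\tilde B$ regular. Invariance under the half-turn forces $\tilde A=0$. So $f$ is holomorphic outside a set of codimension two, and therefore entire. It is homogeneous of degree $N(\kappa-4-4N)/\kappa<0$, and hence $f=0$.
\end{proof}

\begin{lem}\label{lem:alg}
A solution is algebraic if and only if its $B_{2N}$-orbit is finite.
\end{lem}

\begin{proof}
An algebraic function has finitely many branches. Conversely, if there are finitely many branches, their elementary symmetric polynomials are single-valued on $\Conf$. By \eqref{eq:frob}, after multiplication by a large power of $\prod_{i<k}(x_k-x_i)$ they extend holomorphically across the wall points, and thus to $\C^{2N}$. A homogeneous entire function is a polynomial. So these symmetric polynomials are rational functions.
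\end{proof}

\section{The monodromy representation}\label{sec:monodromy}

For $F:\LP_N\to\C$, write $Z_F:=\sum_\alpha F(\alpha)Z_\alpha$. We extend $F$ linearly to the space $\C[\LP_N]$ of formal combinations of link patterns. Let $\iota_j:\LP_{N-1}\to\LP_N$ insert the link $\{j,j+1\}$. Then \eqref{eq:ASY} reads
\begin{equation}\label{eq:L}
L_jZ_F=Z_{F\circ\iota_j}.
\end{equation}
Every non-empty link pattern has a link between neighbours. By induction, $F\mapsto Z_F$ is therefore injective.

The Temperley--Lieb generators act on $\C[\LP_N]$ as follows. If $\{j,j+1\}\in\alpha$, then $e_j\alpha:=d\alpha$. Otherwise, $e_j\alpha$ is obtained by linking $j$ to $j+1$, and linking their former partners to each other.

\begin{prop}\label{prop:TL}
For all $F$ and $j$, we have $E_jZ_F=Z_{F\circ e_j}$.
\end{prop}

\begin{proof}
Assume first that $\kappa\neq4$, so that $a^4\neq1$. Let $Z$ be any solution. Take $x_j$ and $x_{j+1}$ very close, and carry this pair, without rotating it, to the other side of $x_{j+2}$ through the lower half-plane. This turns $Z$ into $\sigma_j\sigma_{j+1}Z$. The leading coefficient $A|_{s=0}$ does not depend on the position $\xi$ of the pair, so $L_{j+1}\sigma_j\sigma_{j+1}=L_j$. Going through the upper half-plane gives $L_{j+1}\sigma_j^{-1}\sigma_{j+1}^{-1}=L_j$. In other words,
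\[
L_{j+1}\sigma_j=L_j\sigma_{j+1}^{-1},\qquad L_{j+1}\sigma_j^{-1}=L_j\sigma_{j+1}.
\]
Put $X:=L_{j+1}E_j-L_j$ and $Y:=L_jE_{j+1}-L_{j+1}$. By \eqref{eq:E}, the two relations become $a^{-1}X=aY$ and $aX=a^{-1}Y$. Hence $X=Y=0$.

If $|k-j|\geq2$, we may perform the half-turn $\sigma_j$ while keeping $x_k,x_{k+1}$ close. Altogether, on $\cS_N$,
\[
L_jE_j=dL_j,\qquad L_{j\pm1}E_j=L_j,\qquad L_kE_j=E_{j'}L_k\quad(|k-j|\geq2),
\]
where $j'=j$ if $j<k$ and $j'=j-2$ if $j>k$. Link patterns satisfy the matching identities
\[
e_j\iota_j=d\,\iota_j,\qquad e_j\iota_{j\pm1}=\iota_j,\qquad e_j\iota_k=\iota_ke_{j'}\quad(|k-j|\geq2).
\]
By \eqref{eq:L} and induction on $N$, the solution $E_jZ_F-Z_{F\circ e_j}$ is annihilated by every $L_k$. By Lemma \ref{lem:liouville}, it vanishes.

The case $\kappa=4$ follows by continuity. Indeed, the $Z_\alpha$ and the coefficients of \eqref{eq:pfaff} are continuous in $\kappa$. The vectors $U$ at a base point stay bounded as $\kappa\to4$, since otherwise a normalized limit would be a non-zero vector of derivatives of the zero function. So they converge, and so do the analytic continuations.
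\end{proof}

In particular, $\cS_N$ is invariant under $B_{2N}$. Put $M_\beta(\alpha):=d^{\,\ell(\alpha,\beta)}$, so that $Z^\beta=Z_{M_\beta}$, and let $\cM_N$ be the span of the $Z^\beta$. We have $M_\beta\circ e_j=M_{e_j\beta}$, where $M_\beta$ is extended linearly in $\beta$. Thus $\cM_N$ is invariant too. The next lemma is a standard property of Temperley--Lieb modules, see \cite{RSA}.

\begin{lem}\label{lem:socle}
Every non-zero invariant subspace of $\cS_N$ contains $\cM_N$. Consequently, $\cM_N$ is irreducible, and it is the only non-zero invariant subspace on which $B_{2N}$ can act through a finite group.
\end{lem}

\begin{proof}
For $\alpha_0,\beta\in\LP_N$, consider the planar diagram made of $\beta$ on one side and $\alpha_0$ on the other. It acts by $\alpha\mapsto M_\beta(\alpha)\alpha_0$. Like every planar diagram, it is a product of the $e_j$. By Proposition \ref{prop:TL}, an invariant subspace containing $Z_F$ therefore contains $F(\alpha_0)Z^\beta$ for all $\alpha_0,\beta$. This proves the first claim. A representation of a finite group is a direct sum of irreducible ones, which gives the last claim.
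\end{proof}

A group is \emph{virtually abelian} if it has an abelian subgroup of finite index.

\begin{lem}\label{lem:list}
Let $N\geq2$, and suppose that $B_{2N}$ acts on $\cM_N$ through a virtually abelian group. Then either $q\in\{1,2,3,4\}$, or $N=2$ and $q=(5\pm\sqrt5)/2$. In the latter case, $\cM_2=\cS_2$ and $B_4$ acts on it through a finite group.
\end{lem}

Note that, for $\kappa\in(8/3,8)$, the first alternative singles out exactly the values in \eqref{eq:table}, and the second the four values in Theorem \ref{thm:main}(2).

\begin{proof}
Assume $q\neq1$. For $p=2,3$, let $\rho_p$ be the representation of $B_{p+1}$ on the span of $v_1,\dots,v_p$ given by
\[
\sigma_i=a+a^{-1}e_i,\qquad e_iv=\langle v_i,v\rangle v_i .
\]
Here $\langle v_i,v_i\rangle=d$, $\langle v_i,v_{i\pm1}\rangle=1$, and the other products vanish. If this form is non-degenerate, then $\rho_p$ is irreducible: a non-zero invariant subspace contains some $v_i$, and hence all of them. The two eigenvalues of $\sigma_i$ have ratio $t:=-a^4$, and $q=2-t-t^{-1}$.

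The representation $\rho_2$ is $\C[\LP_2]$, with $v_1=\{12,34\}$ and $v_2=\{14,23\}$. The representation $\rho_3$ is the quotient of $\C[\LP_3]$ by the patterns containing the link $\{5,6\}$, with
\[
v_1=\{12,36,45\},\qquad v_2=\{16,23,45\},\qquad v_3=\{16,25,34\}.
\]
If $p\leq N$, fix a link pattern $\beta'$ on the last $2N-2p$ points. The map $\beta\mapsto Z^{\beta\cup\beta'}$ from $\C[\LP_p]$ to $\cM_N$ commutes with $\sigma_1,\dots,\sigma_{2p-1}$. Since $M_{\beta\cup\beta'}(\alpha\cup\beta')=d^{N-p}M_\beta(\alpha)$, it is injective whenever the matrix \eqref{eq:meander} for $\LP_p$ is invertible. In that case, $\rho_p$ has a virtually abelian image.

We use the following consequence of Clifford's theorem. An irreducible, virtually abelian linear group in prime dimension $p$ is either finite modulo scalars, or permutes $p$ independent lines transitively. This follows by decomposing the space under an abelian normal subgroup of finite index.

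Since $q\neq1$, all this applies to $\rho_2$. Modulo scalars, its image is generated by $\sigma_1\sigma_2$ and $\sigma_1\sigma_2\sigma_1$, whose cube and square, respectively, are central in $B_3$. If two lines are permuted, the first generator fixes both and the second swaps them, so the projective image is finite in this case too. A finite irreducible subgroup of $\mathrm{PGL}_2(\C)$ with such generators is a dihedral group of order six, or the tetrahedral, octahedral or icosahedral group. Hence $t$ has order $2$, $3$, $4$ or $5$, that is, $q\in\{4,3,2,(5\pm\sqrt5)/2\}$.

Let $t$ have order $5$, so that $a$ is a root of unity. The projective image of $\rho_2$ is then a quotient of the $(2,3,5)$ triangle group, which is finite. The determinants of the generators are roots of unity, so the linear image is finite too. On $\C[\LP_2]$ we have $e_3=e_1$, and this proves the last claim.

Suppose finally that $t$ has order $5$ and $N\geq3$. By \eqref{eq:meander}, $\rho_3$ has a virtually abelian image, and it is irreducible since the form has determinant $d(d^2-2)\neq0$. Each $\sigma_i^5$ is scalar, so the $\sigma_i$ cannot permute three lines non-trivially. Hence the image is finite. It remains finite after any Galois conjugation of $a$, so we may assume $d^2=(5-\sqrt5)/2<2$. The matrix $[\langle v_i,v_k\rangle]$ defines a Hermitian form for which the $e_i$ are self-adjoint and the $\sigma_i$ are unitary. Its eigenvalues $d,d\pm\sqrt2$ have different signs. But an irreducible finite group preserves no indefinite Hermitian form. This contradiction completes the proof.
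\end{proof}

\section{The theta functions}\label{sec:theta}

In this section, we fix a column of \eqref{eq:table} and write $g:=N-1$. We have $2h=r/8$ and $\gamma=(r+2)/6$. Besides $|G|=q$, the only property of $\Lambda$ that we use is the following, see \cite[Chapter 4]{CS}:
\begin{equation}\label{eq:norms}
|v|^2\in2\Z_{\geq0}\quad\text{for }v\in\Lambda,\qquad|v|^2\in\gamma+2\Z_{\geq0}\quad\text{for }v\in\Lambda^*\setminus\Lambda .
\end{equation}

We first express $Q_I$ through periods. Let $\sqrt R$ be the branch in $\HH$ that is positive on $(x_{2N},\infty)$. For a real polynomial $P$ of degree less than $g$, the differential $\omega=P(t)\,dt/\sqrt{R(t)}$ is real on the $J$-arcs and imaginary on the $I$-arcs. Put
\[
m_l:=\int_{J_l}\omega,\qquad n_l:=-\ii\int_{I_l}\omega .
\]
By Cauchy's theorem, $\sum m_l=\sum n_l=0$. The function $\operatorname{Im}\int\omega$ is the harmonic function in the definition of $Q_I(n)$. Similarly, $\operatorname{Re}\int\omega$ takes constant values $u_l$ on the $I_l$, with $u_{l+1}-u_l=m_l$. We denote its Dirichlet integral by $Q_J(m)$. By Green's formula,
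\begin{equation}\label{eq:green}
Q_J(m)=Q_I(n)=\langle m,n\rangle:=\sum_lu_ln_l,
\end{equation}
and the polarized identity holds for two differentials.

The maps $P\mapsto m$ and $P\mapsto n$ are isomorphisms onto the hyperplane of vectors with zero sum. The pairing $\langle\cdot,\cdot\rangle$ is unimodular on the integer points of this hyperplane, and the forms $Q_I,Q_J$ are dual with respect to it. As coordinates on the hyperplane, we may use any $g$ of the $N$ entries. In the monomial basis, $P\mapsto n$ has determinant $\pm\pi^gD_I$. We define $D_J>0$ in the same way from $P\mapsto m$, so that $\det Q_J=D_I/D_J$. We extend $Q_I$, $Q_J$ and the pairing to $\R^r$-valued vectors by summing over coordinates.

For $\cA\in\{I,J\}$ and $\mu\in G_0$, put
\begin{align*}
T^\cA_\mu&:=\prod_{i<j}(x_j-x_i)^{-\frac r8}\,D_\cA^{-\frac r2}\sum_{p_l\in\mu_l,\ \sum p_l=0}e^{-\pi Q_\cA(p)},\\
F^\cA_\mu(\alpha)&:=d^{\,k_\cA(\alpha)-N}\,\mathbf 1\{\mu\text{ is neutral for }\pi_\cA(\alpha)\},\qquad W^\cA_\mu:=Z_{F^\cA_\mu}.
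\end{align*}
Theorem \ref{thm:theta} states that $W^I=T^I$. The matrix $\ii Q_\cA$ is the normalized period matrix of the curve $y^2=R(t)$, with the $A$-cycles surrounding $g$ arcs of the family $\cA$. By Riemann's bilinear relations, $D_\cA\neq0$ and $\operatorname{Re}Q_\cA>0$ after any analytic continuation. Thus $T^\cA_\mu$ continues along every path in $\Conf$.

The expression $\chi(\mu,\nu):=e^{2\pi\ii\langle m,n\rangle}$, where $m,n$ are zero-sum representatives of $\mu,\nu$, is a perfect pairing on $G_0$. So the matrix $\mathcal F:=[q^{-g/2}\chi(\mu,\nu)]_{\nu,\mu}$ is unitary.

\begin{lem}\label{lem:dual}
We have $T^I=\mathcal FT^J$ and $W^I=\mathcal FW^J$.
\end{lem}

\begin{proof}
The lattice $\Lambda^*$ has covolume $q^{-1/2}$. By Poisson summation,
\[
\sum_{m_l\in\Lambda^*,\ \sum m_l=0}\chi(m,\nu)\,e^{-\pi Q_J(m)}=q^{g/2}(\det Q_J)^{-r/2}\,\Theta_\nu .
\]
Since $D_J\det Q_J=D_I$, this is the first identity.

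For the second, fix $\alpha$. Suppose $u\in G^N$ is constant on the blocks of $\pi_I(\alpha)$. Then its increments $\mu_l=u_{l+1}-u_l$ are neutral for $\pi_J(\alpha)$, because their sum around each region touching $J$-arcs telescopes. This produces $q^{k_I-1}=q^{N-k_J}$ different $\mu$, and hence all the neutral ones. Therefore, the sum of $\chi(\mu,\nu)$ over the neutral $\mu$ equals $q^{k_I-1}$ if $\nu$ is neutral for $\pi_I(\alpha)$, and zero otherwise. It remains to note that $d^{-g}\,d^{\,k_J-N}\,q^{k_I-1}=d^{\,k_I-N}$.
\end{proof}

\begin{lem}\label{lem:degen}
Let $N\geq2$, let $(x_j,x_{j+1})$ be the $l$-th arc of the family $\cA$, and let $X$ be either $W^\cA_\mu$ or $T^\cA_\mu$. Near a real wall point $x_j=x_{j+1}$, the following holds.
\begin{enumerate}
\item If $\mu_l\neq0$, then $X=s^{2/\kappa}B$ with $B$ regular.
\item If $\mu_l=0$, then $X=s^{-2h}A$ with $A$ regular. Moreover, $A|_{s=0}$ is the corresponding function $W^\cA$ or $T^\cA$ of the other $2N-2$ points, with the entry $\mu_l$ deleted from $\mu$.
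\end{enumerate}
\end{lem}

\begin{proof}
We have $\{j,j+1\}\in\alpha$ exactly when $\{l\}$ is a block of $\pi_\cA(\alpha)$. In this case, $e_j$ multiplies $\alpha$ by $d$. Otherwise, it detaches $l$ from its block, raising $k_\cA$ by one. Hence $F^\cA_\mu\circ e_j$ equals $0$ if $\mu_l\neq0$, and $dF^\cA_\mu$ if $\mu_l=0$. In the latter case, $F^\cA_\mu\circ\iota_j$ is the corresponding function on $\LP_{N-1}$. The claims for $W$ follow from Proposition \ref{prop:TL}, \eqref{eq:E} and \eqref{eq:L}.

We turn to $T$. Write $R(t)=((t-\xi)^2-s^2/4)\hat R(t)$, and use hats for the objects built from $\hat R$. Denote by $p$ the vector of periods ($m$ or $n$) over the arcs of $\cA$, and choose coordinates that include $p_l$. For fixed $P$, all the entries of $p$ are regular, and $p_l=\pm\pi P(\xi)|\hat R(\xi)|^{-1/2}$ at $s=0$. Also, at $s=0$, the polynomial $P=(t-\xi)\hat P$ gives the differential $\hat P\,dt/\sqrt{\hat R}$. In the basis $1,(t-\xi),(t-\xi)t,\dots,(t-\xi)t^{g-2}$, the period matrix is thus block triangular at $s=0$. Hence $D_\cA$ is regular, with
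\[
D_\cA|_{s=0}=|\hat R(\xi)|^{-1/2}\hat D_\cA .
\]
The product $\prod(x_k-x_i)^{-r/8}$ is $s^{-2h}$ times a regular function. At $s=0$, this function equals $|\hat R(\xi)|^{-r/4}$ times the product for the remaining points. The powers of $\hat R(\xi)$ cancel in $T$. So the prefactor of $T$ is $s^{-2h}$ times a regular function, whose restriction to $s=0$ is the prefactor for the remaining points.

Among the periods over the other family, only those over the two arcs adjacent to $(x_j,x_{j+1})$ fail to be regular. For $f$ analytic near $0$ and $c>0$ small,
\[
\int_{s/2}^c\frac{f(t)\,dt}{\sqrt{t^2-s^2/4}}=\frac{\log(1/s)}{\pi}\int_{-s/2}^{s/2}\frac{f(t)\,dt}{\sqrt{s^2/4-t^2}}+(\text{regular}).
\]
This is seen by substituting $t=\frac s2\cosh\theta$ and expanding in powers of $e^\theta$. Thus the two periods are $\pm\pi^{-1}p_l\log(1/s)$ plus regular terms. The signs are opposite, since the periods sum to zero. By \eqref{eq:green} and the positivity of $Q_\cA$,
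\[
Q_\cA(p)=\pi^{-1}|p_l|^2\log(1/s)+\tilde Q(p),
\]
where the form $\tilde Q$ has regular coefficients. For $s=0$ and $p_l=0$, we have $P=(t-\xi)\hat P$, so that $\tilde Q=\hat Q_\cA$, which is positive definite. It follows that
\[
\sum_pe^{-\pi Q_\cA(p)}=\sum_ps^{|p_l|^2}e^{-\pi\tilde Q(p)},
\]
and that the series converges normally for small complex $s$. Both claims now follow from \eqref{eq:norms} and $-2h+\gamma=2/\kappa$.
\end{proof}

By \eqref{eq:norms}, the number $e^{\ii\pi|\mu_l|^2}$ is well defined for $\mu_l\in G$. Lemma \ref{lem:degen} implies that, for both $X=W$ and $X=T$,
\begin{equation}\label{eq:weil}
\sigma_jX^\cA_\mu=-a^{-3}\,e^{\ii\pi|\mu_l|^2}X^\cA_\mu,\qquad\text{where }(x_j,x_{j+1})\text{ is the }l\text{-th arc of }\cA .
\end{equation}
Together with Lemma \ref{lem:dual}, this gives $\sigma_jX^I=U_jX^I$. Here $U_j$ is a constant unitary matrix, the same for $W$ and for $T$. It is diagonal for odd $j$, and conjugate by $\mathcal F$ to a diagonal matrix for even $j$.

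\begin{proof}[Proof of Theorem \ref{thm:theta}]
For $N=1$, both sides equal $(x_2-x_1)^{-r/8}$. Let $N\geq2$, assume the result for $N-1$, and put $V^\cA:=W^\cA-T^\cA$. Since $\mathcal F$ and the $U_j$ are unitary,
\[
\Phi:=\|V^I\|^2=\|V^J\|^2
\]
extends to a single-valued symmetric function on $\Conf$.

By Lemma \ref{lem:dual}, the induction hypothesis holds for both families of arcs. So the leading coefficients in Lemma \ref{lem:degen}(2) cancel. Near each real wall point, the components of the appropriate vector $V^\cA$ are therefore $O(|s|^{2-2h})$ or $O(|s|^{2/\kappa})$. As $2h\leq1$, we get $\Phi\to0$ there.

Fix real $x_2<\dots<x_{2N}$, and view $\Phi$ as a function of $x_1\in\C\setminus\{x_2,\dots,x_{2N}\}$. Locally, it is the squared norm of a holomorphic vector, so it is subharmonic. By its symmetry, it tends to zero at each of $x_2,\dots,x_{2N}$.

We claim that $\Phi$ is bounded near $x_1=\infty$. By M\"obius covariance, $(-x_1)^{2h}W^J$ is holomorphic in $1/x_1$ at the origin. The function $T^J$ is determined by the periods over $J_1,\dots,J_{N-1}$ and $I_2,\dots,I_N$. After multiplication by $(-x_1)^{1/2}$, these periods are holomorphic in $1/x_1$. At $1/x_1=0$, they become the periods of a smooth curve with a branch point at infinity. Thus $T^J$ is a holomorphic function of $1/x_1$ times $(-x_1)$ to the power
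\[
-(2g+1)\frac r8+\frac{gr}4=-2h .
\]
Since $h\geq0$, the claim follows.

A bounded subharmonic function on the plane minus a finite set is constant. Hence $\Phi\equiv0$, which proves \eqref{eq:theta}. Dividing by the case $\nu=0$ gives the formula for the probability.
\end{proof}

\begin{lem}\label{lem:finite}
The functions $W^I_\nu$, $\nu\in G_0$, span $\cM_N$, and $B_{2N}$ acts on this space through a finite group.
\end{lem}

\begin{proof}
The span is non-zero and invariant. By Lemma \ref{lem:socle}, it suffices to show that the $U_j$ generate a finite group. Let $\mathcal H$ be the finite group of operators on $\C^{G_0}$ generated by the translations, the multiplications by characters, and the twelfth roots of unity. It acts irreducibly, and it is normalized by $\mathcal F$. Since
\[
e^{\ii\pi|u+v|^2}=e^{\ii\pi|u|^2}e^{\ii\pi|v|^2}e^{2\pi\ii\,u\cdot v},
\]
it is also normalized by the diagonal operators in \eqref{eq:weil}. So the $U_j$ normalize $\mathcal H$. By Schur's lemma, the group they generate is finite modulo scalars. Their determinants are roots of unity, and hence the group is finite.
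\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

A ratio of two transcendental functions can be algebraic. The following lemma rules this out for connection probabilities.

\begin{lem}\label{lem:ratio}
Let $Z\in\cS_N$ and $\beta\in\LP_N$. If $P:=Z/Z^\beta$ is algebraic and non-constant, then $B_{2N}$ acts on $\cM_N$ through a virtually abelian group.
\end{lem}

\begin{proof}
Some finite-index subgroup $H$ of the pure braid group fixes $P$. For $b\in H$, both $Y:=bZ^\beta$ and $PY=bZ$ solve \eqref{eq:BPZ}. Therefore,
\begin{equation}\label{eq:ratio}
\frac\kappa2\pa_i^2P+\kappa\,\pa_iP\;\frac{\pa_iY}{Y}+\sum_{j\neq i}\frac{2\,\pa_jP}{x_j-x_i}=0,\qquad i=1,\dots,2N.
\end{equation}
Suppose that $\pa_iP\equiv0$ for some $i$. Then the last sum vanishes, while its numerators do not depend on $x_i$. This forces $\pa_jP\equiv0$ for all $j$, contrary to the assumption. So no $\pa_iP$ vanishes identically.

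Subtracting from \eqref{eq:ratio} the same equation for $b=1$, we get $\pa_i(Y/Z^\beta)=0$ for all $i$. Thus $H$ fixes the line $\C Z^\beta$, and this line has a finite orbit under $B_{2N}$. By Lemma \ref{lem:socle}, the lines of the orbit span $\cM_N$. The subgroup that fixes each of them has finite index and acts diagonally.
\end{proof}

To pass from linear combinations to events, we need a combinatorial fact. Let $f_S$ be the indicator of $\cE_S$, viewed as a function of a non-crossing partition of $[N]:=\{1,\dots,N\}$. For $T\subset[N]$, let $\pi_T$ be the partition consisting of the block $T$ and singletons. Then $f_S(\pi_T)=\mathbf 1\{S\subset T\}$, so the $f_S$ are linearly independent.

\begin{lem}\label{lem:boolean}
Suppose that $f=\sum_{S\neq\emptyset}c_Sf_S$, where the sum is over sets of even size, takes only the values $0$ and $1$. Then $f=0$ or $f=f_S$ for some $S$.
\end{lem}

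\begin{proof}
We argue by induction on $N$, the case $N=1$ being trivial. Restrict $f$ to the partitions in which $i$ is a singleton. This removes the terms with $i\in S$. By the induction hypothesis, at most one set $S$ with $c_S\neq0$ avoids $i$, and its coefficient is $1$. Hence,
\[
f=f_{S_1}+\dots+f_{S_m}+cf_{[N]},
\]
where the complements $T_k:=[N]\setminus S_k$ are non-empty and pairwise disjoint, and the last term is absent ($c=0$) if $N$ is odd. Evaluating at the one-block partition gives $m+c\in\{0,1\}$. In particular, $c$ is an integer, and we are done if $c\geq0$.

Suppose $c<0$, so that $N$ is even. Consider the pairings
\[
\pi^+:=\{\{1,2\},\{3,4\},\dots\},\qquad\pi^-:=\{\{2,3\},\dots,\{N,1\}\}.
\]
Since $f(\pi^\pm)\geq0$, each of them has at least $-c$ of the sets $S_k$ among the unions of its pairs. No non-empty proper subset of $[N]$ is a union of pairs for both. Thus $-2c\leq m\leq1-c$, which gives $c=-1$ and $m=2$. Moreover, one of the two sets, say $S_1$, is a union of pairs of $\pi^+$. So $T_1$ contains elements of both parities.

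Choose $j\in T_2$ and $i\in T_1$ of opposite parities, and a non-crossing pairing $\pi$ of $[N]$ that contains $\{i,j\}$. This block meets each of $S_1,S_2$ in exactly one element. Hence $f(\pi)=-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ising}]
Let $Z\in\cS_N$ be non-zero and algebraic. By Lemma \ref{lem:alg}, its orbit is finite, so $B_{2N}$ acts on the span of the orbit through a finite group. By Lemma \ref{lem:socle}, this span is $\cM_N$. Conversely, if the action on $\cM_N$ is finite, then all its elements are algebraic by Lemma \ref{lem:alg}. Thus, the algebraic elements of $\cS_N$ form the space $\cM_N$ if the action on $\cM_N$ is finite, and the zero space otherwise.

By Lemmas \ref{lem:list} and \ref{lem:finite}, this action is finite in cases (1) and (2), and it is not even virtually abelian in case (3). Lemma \ref{lem:finite} and Theorem \ref{thm:theta} identify $\cM_N$ with the span of the functions \eqref{eq:theta} in case (1). In case (2), $\cM_2=\cS_2$. This proves (1)--(3).

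Next, $\E_\beta[\varphi]=Z_{\varphi M_\beta}/Z^\beta$. If $\varphi$ is non-constant, so is this ratio, because the $Z_\alpha$ are linearly independent. In cases (1) and (2), the denominator is algebraic, so the ratio is algebraic if and only if the numerator is. In case (3), the numerator is not algebraic, and neither is the ratio, by Lemma \ref{lem:ratio}. This completes the proof of Theorem \ref{thm:main}.

Now let $\kappa=16/3$ and $N\geq2$; for $N=1$ there is nothing to prove. We have $G=\Z/2\Z$, and elements $\nu\in G_0$ are the indicators of sets $S$ of even size. The corresponding function $F^I_\nu$ is $d^{-N}M_{\beta_0}f_S$. By Theorem \ref{thm:main}, $\PP_{\beta_0}(\cE)$ is algebraic if and only if $\mathbf 1_\cE=\sum_Sc_Sf_S$ for some constants $c_S$. Here $f_\emptyset=1$, and $c_\emptyset$ is the value of $\mathbf 1_\cE$ at the partition into singletons. Passing to the complement if necessary, we may assume $c_\emptyset=0$. By Lemma \ref{lem:boolean}, $\cE$ is then either a parity event or the empty set, which is the complement of $\cE_\emptyset$.

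Finally, $\PP_\beta(\alpha)$ is algebraic if and only if $Z_\alpha$ is, so we may take $\beta=\beta_0$. For $N\geq3$, neither a parity event nor its complement consists of a single pattern. This is clear for $S=\emptyset$. For $S\neq\emptyset$, the event $\cE_S$ contains the one-block partition, and also $\pi_S$ (if $S\neq[N]$) or $\pi^+$ (if $S=[N]$). Its complement contains the partition into singletons, and also $\pi_T$ for any two-element set $T\neq S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, and I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem{BBK} M.~Bauer, D.~Bernard, and K.~Kyt\"ol\"a. Multiple Schramm--Loewner evolutions and statistical mechanics martingales. \emph{J. Stat. Phys.} 120 (2005).

\bibitem{ChS} D.~Chelkak and S.~Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.} 189 (2012).

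\bibitem{CHW} M.~Chen, C.~Huang, and H.~Wu. Classification of commutation relation for multi-chordal SLE. arXiv:2610.04362.

\bibitem{CGL} M.~Cheng, T.~Gannon, and G.~Lockhart. Modular exercises for four-point blocks -- I. Preprint, 2020.

\bibitem{CS} J.~Conway and N.~Sloane. \emph{Sphere packings, lattices and groups}. Springer, 3rd edition, 1999.

\bibitem{Deligne} P.~Deligne. La s\'erie exceptionnelle de groupes de Lie. \emph{C. R. Acad. Sci. Paris} 322 (1996).

\bibitem{DGG} P.~Di~Francesco, O.~Golinelli, and E.~Guitter. Meanders and the Temperley--Lieb algebra. \emph{Comm. Math. Phys.} 186 (1997).

\bibitem{Dubedat} J.~Dub\'edat. Commutation relations for Schramm--Loewner evolutions. \emph{Comm. Pure Appl. Math.} 60 (2007).

\bibitem{FFK} G.~Felder, J.~Fr\"ohlich, and G.~Keller. Braid matrices and structure constants for minimal conformal models. \emph{Comm. Math. Phys.} 124 (1989).

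\bibitem{FLPW} Y.~Feng, M.~Liu, E.~Peltola, and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

\bibitem{FPW} Y.~Feng, E.~Peltola, and H.~Wu. Connection probabilities of multiple FK-Ising interfaces. \emph{Probab. Theory Related Fields} 189 (2024). arXiv:2205.08800.

\bibitem{FK} S.~Flores and P.~Kleban. A solution space for a system of null-state partial differential equations, Parts 1--4. \emph{Comm. Math. Phys.} 333 (2015).

\bibitem{FSKZ} S.~Flores, J.~Simmons, P.~Kleban, and R.~Ziff. A formula for crossing probabilities of critical systems inside polygons. \emph{J. Phys. A} 50 (2017).

\bibitem{FLW} M.~Freedman, M.~Larsen, and Z.~Wang. The two-eigenvalue problem and density of Jones representation of braid groups. \emph{Comm. Math. Phys.} 228 (2002).

\bibitem{GKO} P.~Goddard, A.~Kent, and D.~Olive. Virasoro algebras and coset space models. \emph{Phys. Lett. B} 152 (1985).

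\bibitem{GJ} D.~Goldschmidt and V.~Jones. Metaplectic link invariants. \emph{Geom. Dedicata} 31 (1989).

\bibitem{IzyurovFree} K.~Izyurov. Smirnov's observable for free boundary conditions, interfaces and crossing probabilities. \emph{Comm. Math. Phys.} 337 (2015).

\bibitem{Izyurov} K.~Izyurov. On multiple SLE for the FK--Ising model. arXiv:2003.08735.

\bibitem{Jones} V.~Jones. Braid groups, Hecke algebras and type $\mathrm{II}_1$ factors. In \emph{Geometric methods in operator algebras (Kyoto, 1983)}, Longman, 1986.

\bibitem{KW} R.~Kenyon and D.~Wilson. Boundary partitions in trees and dimers. \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{KP} K.~Kyt\"ol\"a and E.~Peltola. Pure partition functions of multiple SLEs. \emph{Comm. Math. Phys.} 346 (2016).

\bibitem{Lawrence} R.~Lawrence. Homological representations of the Hecke algebra. \emph{Comm. Math. Phys.} 135 (1990).

\bibitem{MMS} S.~Mathur, S.~Mukhi, and A.~Sen. On the classification of rational conformal field theories. \emph{Phys. Lett. B} 213 (1988).

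\bibitem{MW} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{OpenAI} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.

\bibitem{PW} E.~Peltola and H.~Wu. Global and local multiple SLEs for $\kappa\leq4$ and connection probabilities for level lines of GFF. \emph{Comm. Math. Phys.} 366 (2019).

\bibitem{RSA} D.~Ridout and Y.~Saint-Aubin. Standard modules, induction and the structure of the Temperley--Lieb algebra. \emph{Adv. Theor. Math. Phys.} 18 (2014).

\bibitem{Schramm} O.~Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.} 118 (2000).

\bibitem{Schwarz} H.~A.~Schwarz. Ueber diejenigen F\"alle, in welchen die Gaussische hypergeometrische Reihe eine algebraische Function ihres vierten Elementes darstellt. \emph{J. Reine Angew. Math.} 75 (1873).

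\bibitem{ST} Ya.~Stanev and I.~Todorov. On the Schwarz problem for the $\widehat{su}_2$ Knizhnik--Zamolodchikov equation. \emph{Lett. Math. Phys.} 35 (1995).

\bibitem{TK} A.~Tsuchiya and Y.~Kanie. Vertex operators in conformal field theory on $\mathbb P^1$ and monodromy representations of braid group. \emph{Adv. Stud. Pure Math.} 16 (1988).

\bibitem{Zam} Al.~Zamolodchikov. Conformal scalar field on the hyperelliptic curve and critical Ashkin--Teller multipoint correlation functions. \emph{Nuclear Phys. B} 285 (1987).

\bibitem{Zhan} D.~Zhan. Trivariate hypergeometric series formulas for pure partition functions of multiple $3$-SLE$_\kappa$. arXiv:2606.14038.

\end{thebibliography}

\end{document}
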